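\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sharp Curvature Estimates of All Orders for Yang-Mills Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a Yang-Mills connection over a Riemannian ball $B_2$ of dimension $n\ge4$, with $\int_{B_2}|F_A|^2\le\Lambda$. Naber and Valtorta bounded $\int_{B_1}|\nabla^2F_A|$ by an unspecified function of $\Lambda$ and of the structure group. We show that every derivative of the curvature obeys the corresponding critical estimate, with the optimal dependence on the energy:
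\[
\int_{B_1}|\nabla^jF_A|^{\frac4{j+2}}\le C\big(\Lambda+\Lambda^{\frac2{j+2}}\big)\qquad\text{for all }j\ge1 .
\]
The constant depends on neither $\Lambda$ nor the group. Behind this is the fact that the scale invariant curvature, raised to any positive power, is summable over all locations and scales. It follows that the $\delta$-necks of $A$ carry energy $O(\delta^{2-q})$ for every $q>0$, and we obtain a new proof of the energy identity, valid away from a set of dimension $n-5$. The main tool is a dichotomy for the $L^2$ height excess of the energy measure which is uniform in the density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study smooth Yang-Mills connections $A$ on principal $G$-bundles over a Riemannian manifold $(M^n,g)$, $n\ge4$. Here $G$ is a compact group of orthogonal matrices, and its Lie algebra carries the Hilbert-Schmidt norm. Our questions are local, so we fix a ball $B_2=B_2(p)$ with compact closure on which
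\begin{equation}\label{e:geom}
|\sec|\le K^2,\qquad \mathrm{inj}\ge K^{-1}.
\end{equation}

A sequence $A_i$ of such connections with bounded energy may concentrate. By Tian \cite{Ti}, along a subsequence
\begin{equation}\label{e:limit}
|F_{A_i}|^2dv_g\to\mu_\infty=|F_{A_\infty}|^2dv_g+\nu ,
\end{equation}
where the defect measure $\nu$ is $(n-4)$-rectifiable. The energy identity asserts that the density of $\nu$ is almost everywhere a sum of energies of Yang-Mills connections over $S^4$. Rivi\`ere \cite{Ri} proved this for $n=4$, and for $n>4$ under the hypothesis that $\nabla^2F_{A_i}$ is bounded in $L^1$. Naber and Valtorta \cite{NV19} proved it in general, and showed that Rivi\`ere's hypothesis always holds:
\begin{equation}\label{e:NV}
\int_{B_2}|F_A|^2\le\Lambda\quad\Longrightarrow\quad\int_{B_1}|\nabla^2F_A|\le C(n,K,G,\Lambda).
\end{equation}
They later obtained the energy identity for harmonic maps by other means \cite{NV24}. To our knowledge \eqref{e:NV} has remained the strongest estimate of its kind for general Yang-Mills connections in dimensions $n>4$.

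Two questions are left open by \eqref{e:NV}. The first is how the bound depends on $\Lambda$ and $G$. Its proof combines compactness arguments at bounded energy with an induction on the energy, and gives no rate. The second concerns higher derivatives. For each $j$ the integral of $|\nabla^jF_A|^{4/(j+2)}$ scales like the energy. The $\epsilon$-regularity theorem and a covering argument bound $\nabla^jF_A$ in weak $L^{4/(j+2)}$, and \eqref{e:NV} is the strong bound for $j=2$. One would like the strong bound for all $j$. We answer both questions.

\subsection{Main Results for a Fixed Connection}

\begin{theorem}[Critical Estimates of All Orders]\label{t:main}
Let $A$ be a Yang-Mills connection satisfying \eqref{e:geom} and $\int_{B_2}|F_A|^2\le\Lambda$. Then for every $j\ge1$
\begin{equation}\label{e:main}
\int_{B_1}|\nabla^jF_A|^{\frac4{j+2}}\le C\big(\Lambda+\Lambda^{\frac2{j+2}}\big).
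\end{equation}
For $j\le2$ we have $C=C(n,K)$. For $j\ge3$ the constant also depends on $j$ and on $\max_{l\le j}\sup_{B_2}|\nabla^l\Rm|$. In particular
\[
\int_{B_1}|\nabla^2F_A|\le C(n,K)\big(\Lambda+\sqrt\Lambda\big).
\]
\end{theorem}

\begin{remark}\label{r:sharp}
The theorem is optimal for all $n$, $j$ and $\Lambda$. Already for $G=\mathrm{SU}(2)$ on a Euclidean ball, the supremum of the left side of \eqref{e:main} is at least $c(n,j)(\Lambda+\Lambda^{2/(j+2)})$, and no exponent larger than $\frac4{j+2}$ admits a bound in terms of the energy. See Section \ref{s:examples}.
\end{remark}

All of these estimates come from one statement which involves no derivatives. For $x\in B_{7/4}$ define the regularity scale, and the curvature seen at that scale, by
\[
r_A(x)=\sup\big\{r\le\tfrac14:\ |F_A|\le r^{-2}\text{ on }B_r(x)\big\},\qquad
\epsilon_A(x)=r_A(x)^2\sup_{B_{r_A(x)/2}(x)}|F_A| .
\]
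Then $r_A$ is $1$-Lipschitz and $\epsilon_A\le1$. One should think of $\epsilon_A$ as having definite size on bubbles and being small on the necks between them.

\begin{theorem}[Summability over Scales]\label{t:sum}
Under the assumptions of Theorem \ref{t:main}, for every $0<q\le2$
\begin{equation}\label{e:sum}
\int_{B_{3/2}}\epsilon_A^{\,q}\,r_A^{-4}\le C(n,K,q)\big(\Lambda+\Lambda^{q/2}\big).
\end{equation}
\end{theorem}

The case $q=2$ amounts to the energy bound, $q=1$ gives the Hessian estimate, and for $q=0$ the statement is false. Since $r_A^2|F_A|\le\epsilon_A$, we get at once a rate for the energy in the necks:
\begin{equation}\label{e:neck}
\int_{B_1\cap\{r_A^2|F_A|\le\delta\}}|F_A|^2\le C(n,K,q)\,\delta^{2-q}\big(\Lambda+\Lambda^{q/2}\big)\qquad\text{for all }\delta>0 .
\end{equation}
No symmetry of $A$ is assumed here and no set is discarded. A single instanton shows that the power of $\delta$ cannot exceed $2$.

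\begin{remark}
The proofs of Theorems \ref{t:main} and \ref{t:sum} use only the stationary equation, $\epsilon$-regularity, and the Yang-Mills equation where $r_A>0$. By the $\epsilon$-regularity theorem of \cite{TT}, they therefore also apply to admissible stationary connections on a Euclidean ball. In that case one integrates over the regular set and lets the constants depend on $G$.
\end{remark}

\subsection{Main Result for Limits of Connections}

Now fix $G$ and a sequence as in \eqref{e:limit}. By monotonicity the density
\[
e(x)=\lim_{r\to0}\frac{\mu_\infty(B_r(x))}{\omega_{n-4}r^{n-4}}
\]
exists at every point. It agrees $\cH^{n-4}$-a.e.\ with the density of $\nu$.

\begin{definition}\label{d:bubble}
A \emph{bubble} $B$ is a nonflat Yang-Mills connection on $\R^4$ with finite energy $E[B]=\int_{\R^4}|F_B|^2$. It \emph{occurs at $x$} if there are $x_i\to x$ and $s_i\to0$ such that the blow ups of $A_i$ at $x_i$ and scale $s_i$ converge to the pullback of $B$ to $\R^{n-4}\times\R^4$, smoothly modulo gauge away from finitely many planes $\R^{n-4}\times\{w\}$. Bubbles with data $(x_i,s_i)$ and $(x_i',s_i')$ are \emph{distinct} if
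\[
\frac{s_i}{s_i'}+\frac{s_i'}{s_i}+\frac{d(x_i,x_i')}{s_i+s_i'}\to\infty .
\]
\end{definition}

\begin{theorem}[Energy Identity Away from Codimension Five]\label{t:identity}
There is a set $\cS\subseteq B_2$ of Hausdorff dimension at most $n-5$, empty if $n=4$, with the following property. For each $x\in B_2\setminus\cS$ there are distinct bubbles $B^1,\dots,B^N$, $0\le N\le C(n)e(x)$, which occur at $x$ along a common subsequence and satisfy
\[
e(x)=\sum_{b=1}^NE[B^b].
\]
\end{theorem}

In \cite{NV19} the identity is stated off an $\cH^{n-4}$-null set. The smaller exceptional set comes from the standard stratification, and one could also reach it by applying the results of \cite{NV19} to tangent measures. We include the theorem because \eqref{e:sum} gives it a short independent proof. Note that $\cS$ is not the singular set of $A_\infty$, and we make no claim on Tian's conjecture about the dimension of the latter.

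\subsection{Outline of the Argument}

We use neither the annular regions nor the harmonic gauges of \cite{NV19}. Our basic quantity is the height excess of the energy measure,
\[
H(x,r)=\inf_L\ r^{2-n}\int_{B_{8r}(x)}d_L^2\,|F_A|^2 ,
\]
where $L$ ranges over affine $(n-4)$-planes and $d_L$ is the distance to $L$. In codimension four $d_L^{-2}$ is locally integrable, and so $H$ controls $\epsilon_A^2$ at the regularity scale. Thus we need to sum $H^\alpha$ over all balls above the regularity scale, for arbitrarily small $\alpha>0$.

Theorem \ref{t:dichotomy} says that on any such ball one of three things happens. First, the monotone density may drop by an amount which pays for $H^\alpha$. If it does not, the energy concentrates near a plane and we blow up its height. The mean of the height becomes a harmonic function, and the curvature away from the plane becomes a Maxwell field which extends across the plane. Both contribute an excess which decays. What remains is the variance of the height. If the variance vanishes, then $H$ decays at the next scale. If it does not, then $H$ grows at smaller scales on a set of positive measure. In either case the excess is a small fraction of the excess at other scales, and it is absorbed when we sum.

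To get a bound linear in $\Lambda$ we allow unbounded densities in the blow up, and we measure the drop of a \emph{bounded} function of the density. The total drop is then at most a constant times $\Lambda$.

The estimate of tilt by height and the harmonic blow up go back to Allard \cite{Al72}, and the splitting of the height into its mean and a remainder to Almgren \cite{Alm}. Limiting height moments at higher multiplicity also appear for stationary varifolds in \cite{OAI}, and excess decay for a diffuse energy is proved in \cite{DHP} for the abelian Higgs model. Control of best planes by the drop of a monotone quantity is central to \cite{NV17}, and we use cone splitting as in \cite{CN}. In dimension four, weighted energy identities were applied to necks in \cite{Wa}. The slicing in Section \ref{s:identity} follows \cite{Lin,Ti,Ri}.

\section{Preliminaries}

We write $F=F_A$ and $\mu=|F|^2dv_g$, where $|F|^2=\sum_{a,b}|F_{ab}|^2$ in an orthonormal frame. We call $B_2(p)$ \emph{normalized} if $K\le c(n)$ and the ball lies in a chart with $|g_{ab}-\delta_{ab}|+|\partial g_{ab}|\le c(n)$, for a small constant $c(n)$. By the existence of harmonic coordinates \cite{JK}, under \eqref{e:geom} every ball of radius $c(n,K)$ centered in $B_{3/2}$ is normalized after rescaling. On a normalized ball, planes and the distance $d_L$ refer to the chart, while balls are geodesic.

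\subsection{The Stationary Equation and Monotonicity}

Let $F[v]=F(v,\cdot)$ and $Q(v,w)=4\langle F[v],F[w]\rangle$. Thus $Q\ge0$ and $\tr Q=4|F|^2$. For compactly supported vector fields $X$ we have \cite{Pr,Ti}
\begin{equation}\label{e:stat}
\int|F|^2\dv X-\langle Q,\nabla X\rangle=0 .
\end{equation}
If all terms are computed with the Euclidean metric of a chart, then \eqref{e:stat} holds up to an error of at most
\begin{equation}\label{e:error}
C(n)\|g-\delta\|_{C^1}\|X\|_{C^1}\,\mu(\supp X).
\end{equation}
On a normalized ball, Price's monotonicity formula says that
\[
\theta_r(x)=\exp(r^2)\,r^{4-n}\mu(B_r(x))
\]
is nondecreasing in $r$. We only use $r\le1$, where $\exp(r^2)\le3$.

Suppose that $g_i\to\delta$ in $C^1$, and that for some constants $c_i>0$ the measures $c_i\mu_i$ converge to a Radon measure $\bar\mu$. Along a subsequence $c_iQ_i\,dv_{g_i}\to\Pi\,\bar\mu$, where $\Pi\ge0$ and $\tr\Pi=4$, and the pair $(\bar\mu,\Pi\bar\mu)$ satisfies the Euclidean form of \eqref{e:stat}. Testing with radial fields gives
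\begin{equation}\label{e:mono}
t^{4-n}\bar\mu(B_t(y))-s^{4-n}\bar\mu(B_s(y))=\int_{B_t(y)\setminus B_s(y)}\frac{\Pi_x(x-y,x-y)}{|x-y|^{n-2}}\,d\bar\mu(x).
\end{equation}
Testing with $X=\psi v$ for a constant vector $v$ gives, on any open set,
\begin{equation}\label{e:split}
\Pi v=0\ \ \bar\mu\text{-a.e.}\quad\Longrightarrow\quad\partial_v\bar\mu=0 .
\end{equation}

\subsection{Tilt and Height}

Given an affine $(n-4)$-plane $L$ we write points as $(y,z)$, with $y\in L$ and $z\in L^\perp=\R^4$, so that $d_L=|z|$. We write $dy$ for $\cH^{n-4}|_L$ and set $|F[L]|^2=\sum_b|F[\partial_{y^b}]|^2$. If $n=4$ then $L$ is a point and all statements about $y$-derivatives are vacuous.

\begin{lemma}\label{l:tilt}
For bounded open sets $U'\Subset U$ in the chart there is $C=C(U',U,L)$ with
\[
\int_{U'}|F[L]|^2\le C\int_U|z|^2d\mu+C\|g-\delta\|_{C^1}\,\mu(U).
\]
\end{lemma}

\begin{proof}
Choose $\phi\in C_c^\infty(U)$ which equals $1$ on $U'$ and is independent of $z$ near $L$. Then $|\nabla_z\phi|\le C|z|$. Since $4|F|^2-\tr_{L^\perp}Q=4|F[L]|^2$, the field $X=\phi^2z$ gives, up to the error \eqref{e:error},
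\[
4\int\phi^2|F[L]|^2=2\int\phi\big(Q(z,\nabla\phi)-|F|^2z\cdot\nabla\phi\big)\le C\int_U|\phi|\,|F[L]|\,|z||F|+|z|^2|F|^2 .
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{Estimates Below the Regularity Scale}

\begin{theorem}[$\epsilon$-Regularity, \cite{Na}, {\cite[Theorem 2.2.1]{Ti}}]\label{t:eps}
There is $\epsilon_0(n)>0$ such that, inside a normalized ball, $r^{4-n}\mu(B_{2r}(x))<\epsilon_0$ implies
\[
r^4\sup_{B_r(x)}|F|^2\le C(n)\,r^{4-n}\mu(B_{2r}(x))\le1 .
\]
\end{theorem}

The constants do not depend on $G$. Indeed, the proof uses only monotonicity and the scalar inequality
\begin{equation}\label{e:bochner}
\Delta|F|\ge-C(n)\big(|F|+|\Rm|\big)|F| ,
\end{equation}
which follows from $\Delta F=F*F+\Rm*F$ and $|[\xi,\eta]|\le2|\xi||\eta|$. Setting $Z_r=\{r_A<r\}$ for $r\le\frac14$, we have in particular
\begin{equation}\label{e:lower}
x\in Z_r\quad\Longrightarrow\quad\mu(B_{2r}(x))\ge\epsilon_0r^{n-4}.
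\end{equation}

\begin{lemma}\label{l:local}
Assume \eqref{e:geom}, and let $x\in B_{3/2}$ and $r=r_A(x)$. Then
\[
\epsilon_A(x)\le C(n,K)\,r^2\fint_{B_r(x)}|F|,\qquad
\Big(\fint_{B_{r/4}(x)}|\nabla^jF|^2\Big)^{1/2}\le C\,r^{-j-2}\epsilon_A(x),
\]
where $C$ has the same dependence as in Theorem \ref{t:main}.
\end{lemma}

\begin{proof}
Rescale so that $r=1$ and $|F|\le1$. The first estimate is the mean value inequality for \eqref{e:bochner}. We have $|\Delta F|\le C|F|$, and integration by parts gives the second estimate for $j=1$. For a compactly supported section $s$, integrating by parts twice and commuting derivatives gives
\[
\int|\nabla^2s|^2\le C(n)\int|\Delta s|^2+(|F|+|\Rm|)|\nabla s|^2+(|F|+|\Rm|)^2|s|^2 .
\]
With $s=\phi F$ for a cutoff $\phi$, this is the case $j=2$. For higher $j$ we have $\Delta\nabla^jF=\sum_{l\le j}(\nabla^lF+\nabla^l\Rm)*\nabla^{j-l}F$. The maximum principle for $\phi^2|\nabla^jF|^2+C|\nabla^{j-1}F|^2$ then gives inductively, on shrinking balls, the pointwise bound $|\nabla^jF|\le C\sup_{B_{1/2}}|F|$.
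\end{proof}

\section{Height Excess and Density Drop}\label{s:dichotomy}

In this section we prove the local inequality on which the paper rests. We work on a normalized ball, and we fix $R=1000$ and $0<\alpha\le\frac12$. Put $\rho(x)=1-d(p,x)$ and $\Phi(t)=1-(1+t)^{-1/2}$. Note that $\Phi$ is increasing and concave, with $0\le\Phi\le1$.

\begin{definition}
The \emph{height excess}, and its \emph{total} over a set $U$ at scale $r$, are
\[
H(x,r)=\inf_L\ r^{2-n}\int_{B_{8r}(x)}d_L^2\,d\mu,\qquad
S(U,r)=r^{-4}\int_{U\cap Z_r}H(x,r)^\alpha\,dv_g(x).
\]
For $\rho(x)>2Rr$ the \emph{density drop} is
\[
W(x,r)=r^{4-n}\sum_{m\ge0}2^{-m}\int_{B_{Rr}(x)}\Big(\Phi\big(\theta_{Rr}(y)\big)-\Phi\big(\theta_{2^{-m}r}(y)\big)\Big)d\mu(y).
\]
\end{definition}

The main result of the section follows. It assumes no bound on the energy.

\begin{theorem}[Excess Dichotomy]\label{t:dichotomy}
Let $a>0$ and $0<\tau\le10^{-2}$ with $\tau^{2\alpha}\le\frac14$. There are $C_1=C_1(n)$ and $C_2=C_2(n,\alpha,\tau,a)$ such that if $x\in Z_r$ and $\rho(x)>2Rr$, then
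\begin{align}
S(B_r(x),\tau r)\le{}&C_1\tau^{2\alpha}r^{n-4}H(x,r)^\alpha+a\sum_{m\ge1}2^{-m}S(B_{2r}(x),\tau^mr)\notag\\
&+C_2\,r^{n-4}\big(W(x,r)+r^\alpha\theta_{Rr}(x)\big).\label{e:dichotomy}
\end{align}
\end{theorem}

For the rest of the section we rescale $B_r(x)$ to unit size and write $B_t=B_t(x)$. The rescaled density, still called $\theta_t$, is $\exp(r^2t^2)\,t^{4-n}\mu(B_t(\cdot))$.

\subsection{Balls of Low Density}

We first show that $W$ sees any ball whose density is much lower than that of its surroundings. As $\mu$ need not be doubling, we use Borel's classical device of passing to a radius of controlled growth.

\begin{lemma}\label{l:low}
Let $x\in Z_1$, $x'\in B_{100}$, and let $t\le8$ be an integer power of $2$. Suppose that
\begin{equation}\label{e:low}
t^{4-n}\mu(B_{3t}(x'))\le\tfrac16R^{4-n}\mu(B_{500}).
\end{equation}
Then $M=\mu(B_t(x'))$ satisfies $\min\{M,M^{1/2}\}\le C(n,t)\,W(x,1)$.
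\end{lemma}

\begin{proof}
Let $y\in B_{2t}(x')$ and $s\le t$. By monotonicity and \eqref{e:low} we have $\theta_s(y)\le\theta_t(y)\le\frac12\theta_R(y)$, and by \eqref{e:lower} we have $\theta_R(y)\ge R^{4-n}\epsilon_0$. Hence $1+\theta_s(y)\le(1-c(n))(1+\theta_R(y))$, and so
\begin{equation}\label{e:Phi}
\Phi(\theta_R(y))-\Phi(\theta_s(y))\ge c(n)\,(1+\theta_s(y))^{-1/2}.
\end{equation}
We may assume $M>0$. Let $t_l=(2-2^{-l})t$ and $M_l=\mu(B_{t_l}(x'))$. The $M_l$ are bounded, so there is a first $l\ge0$ with $M_{l+1}\le2^nM_l$, and then $M_l\ge2^{nl}M$. Take $s=2^{-l-4}t\le1$. For $y\in B_{t_l}(x')$ we have $B_s(y)\subseteq B_{t_{l+1}}(x')$, so $\theta_s(y)\le Cs^{4-n}M_l$. We keep only the term $2^{-m}=s$ of $W$ and use \eqref{e:Phi} to get
\[
W\ge\frac{c\,sM_l}{(1+s^{4-n}M_l)^{1/2}}\ge c\min\big\{sM_l,\,s^{\frac{n-2}2}M_l^{1/2}\big\}\ge c(n,t)\min\big\{2^{(n-1)l}M,\,2^lM^{1/2}\big\}.\qedhere
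\]
\end{proof}

\subsection{Concentration on a Plane}

We now begin the proof of Theorem \ref{t:dichotomy}. The constant $C_1(n)$ will be fixed in Section \ref{ss:end}. Suppose that for each $i$ the inequality fails with $C_2=i$, for some metric, group, connection, point and radius $r_i$. After rescaling, put
\[
H_i=H_i(x,1),\qquad W_i=W_i(x,1),\qquad\Theta_i=\mu_i(B_{500})\ge\epsilon_0 .
\]
The left side of \eqref{e:dichotomy} is at most $C(n,\tau)H_i^\alpha$, because $B_{8\tau}(x')\subseteq B_8$ for $x'\in B_1$. The failure of \eqref{e:dichotomy} therefore gives $H_i>0$ and
\begin{gather}
S_i(B_1,\tau)>C_1\tau^{2\alpha}H_i^\alpha,\label{e:f1}\\
S_i(B_2,\tau^m)\le C(n,\tau,a)\,2^mH_i^\alpha\quad\text{for all }m\ge1,\label{e:f2}\\
W_i=o(H_i^\alpha),\qquad r_i\Theta_i=o(H_i).\label{e:f3}
\end{gather}
For the last relation we used $(r_i\Theta_i)^\alpha\le Cr_i^\alpha\Theta_i$. Since $H_i\le C\mu_i(B_8)\le C\Theta_i$, it implies $r_i\to0$.

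Make an affine change of coordinates so that $x=0$ and $g_i(0)=\delta$. This changes $d_L^2$ by a factor of at most $2$, and now $\|g_i-\delta\|_{C^1}\le Cr_i$. By \eqref{e:f3}, for each fixed $X$ supported in $B_{500}$ the error \eqref{e:error} is $o(H_i)$. We pass to subsequences without comment. In particular $\mu_i/\Theta_i\to\bar\mu$ on the Euclidean ball $B_{500}$, with $\Pi$ as in \eqref{e:mono}.

\medskip\noindent
{\bf Claim 1:} On $B_{100}$ we have $\bar\mu=c_*\cH^{n-4}|_L$ for an affine $(n-4)$-plane $L$ and some $c_*>0$.

\medskip
Since $\mu_i(B_8)\ge\epsilon_0$ and $\alpha\le\frac12$, \eqref{e:f3} gives $W_i=o(\mu_i(B_8)^{1/2})$. By Lemma \ref{l:low}, the inequality \eqref{e:low} with $x'=0$ and $t=8$ must fail for large $i$. Thus $\bar\mu(\overline B_{24})>0$.

Fix $s=2^{-m}$. On $B_{100}$ we have $\theta_s\le\theta_{300}\le C\Theta_i$, and hence
\[
\Phi(\theta_R)-\Phi(\theta_s)\ge\Phi(\theta_{300})-\Phi(\theta_s)\ge c\,\Theta_i^{-3/2}(\theta_{300}-\theta_s).
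\]
As $W_i=o(\Theta_i^{1/2})$, we get $\Theta_i^{-2}\int_{B_{100}}(\theta_{300}-\theta_s)\,d\mu_i\to0$. So each $y\in\supp\bar\mu\cap B_{100}$ is a limit of points $y_i$ with $(\theta_{300}-\theta_s)(y_i)=o(\Theta_i)$, and therefore
\[
300^{4-n}\bar\mu(B_{300}(y))\le s^{4-n}\bar\mu(\overline B_s(y)).
\]
Since $s$ is arbitrarily small, \eqref{e:mono} shows that $t^{4-n}\bar\mu(B_t(y))$ is constant for $0<t<300$, and that $\Pi_{x'}(x'-y)=0$ for $\bar\mu$-a.e.\ $x'\in B_{100}$.

Let $L$ be the affine hull of $\supp\bar\mu\cap B_{100}$. Using finitely many $y$ which span $L$, we find $\Pi v=0$ a.e.\ in $B_{100}$ for all $v$ parallel to $L$. By \eqref{e:split}, $\bar\mu$ is there a positive multiple of Lebesgue measure on $L$. The constancy of $t^{4-n}\bar\mu(B_t(y))$ forces $\dim L=n-4$. \qed

\medskip\noindent
{\bf Claim 2:} For each compact $D\subseteq B_{100}\setminus L$ we have $\mu_i(D)=o(1+H_i)$. Moreover $L$ meets $B_3$.

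\medskip
Cover $D$ by finitely many balls $B_t(x')$ with $t\le1$ dyadic and $\overline B_{4t}(x')\subseteq B_{100}\setminus L$. By Claim 1 each satisfies \eqref{e:low} for large $i$. Its mass $M$ then satisfies $\min\{M,M^{1/2}\}=o\big((1+H_i)^{1/2}\big)$, so that $M=o(1+H_i)$.

If $L$ missed $B_3$, we would have $\epsilon_0\le\mu_i(B_2)=o(1+H_i)$. Then $H_i\to\infty$ and $\mu_i(B_2)=o(H_i)$, which gives $S_i(B_1,\tau)=o(H_i^\alpha)$. This contradicts \eqref{e:f1}. \qed

\subsection{Blow Up of the Height}

Let $L_i$ minimize $\int_{B_8}d_{L_i}^2d\mu_i$ in the present coordinates, and let $h_i$ be the minimum. Then $H_i/2\le h_i\le2H_i$. Comparison with $L$ gives $h_i=o(\Theta_i)$. Since $L$ meets $B_3$, Claim 1 now implies $L_i\to L$. After rigid motions which tend to the identity we may assume $L_i=L$, and we use the coordinates $(y,z)$. By Lemma \ref{l:tilt} and \eqref{e:f3},
\begin{equation}\label{e:tilt}
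\int_{B_8}|z|^2d\mu_i=h_i,\qquad\int_{B_7}|F_i[L]|^2=O(h_i).
\end{equation}
Set $\beta_i=(h_i/c_*\Theta_i)^{1/2}\to0$. On $B_8$ we have the weak limits
\begin{equation}\label{e:moments}
h_i^{-1}\beta_i^2\,\mu_i\to dy,\qquad h_i^{-1}\beta_i\,z\,\mu_i\to f\,dy,\qquad h_i^{-1}|z|^2\mu_i\to\sigma .
\end{equation}
The first is Claim 1, and the third defines $\sigma$. The second has the stated form, with $f:L\cap B_8\to\R^4$ and $\|f\|_{L^2}\le1$, by the Cauchy-Schwarz inequality.

\medskip\noindent
{\bf Claim 3:} On $L\cap B_6$ the function $f$ is harmonic, and $\sigma|_L=w\,dy$ for some $w\in L^1$.

\medskip
Let $\psi\in C_c^\infty(L\cap B_6)$, and let $\chi(z)$ be a cutoff which is supported in $\{|z|<1\}$ and equals $1$ near $0$. For $1\le l\le4$ apply \eqref{e:stat} to
\[
X=\chi(z)\big(z^l\,\nabla\psi(y)-\psi(y)\,\partial_{z^l}\big).
\]
The terms containing $\nabla\chi$ are supported away from $L$, so they are $O(h_i)$. The remaining part of $\dv X$ is $\chi z^l\Delta\psi$. In the remaining part of $\langle Q,\nabla X\rangle$ the two mixed terms $\pm\chi Q(\partial_{z^l},\nabla\psi)$ cancel, which leaves $\chi z^l\langle Q,\nabla^2\psi\rangle=O(|F[L]|^2)$. By \eqref{e:tilt} we get $\int\chi z^l\Delta\psi\,d\mu_i=O(h_i)$. Multiplying by $\beta_i/h_i$ gives $\int f^l\Delta\psi\,dy=0$ in the limit.

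Next let $0<\kappa<1$ and $X=u\,\partial_{y^b}$ with $u=|z|^2\psi(y)\chi(z/\kappa)$. We have $|\nabla u|\le C|z|(|\psi|+\kappa|\nabla\psi|)$ and $|Q(\nabla u,\partial_{y^b})|\le4|\nabla u||F||F[L]|$. Thus \eqref{e:stat} and \eqref{e:tilt} give
\[
\Big|\int\chi(z/\kappa)\,\partial_b\psi\,d\sigma\Big|\le C\big(\|\psi\|_\infty+\kappa\|\nabla\psi\|_\infty\big),
\]
with $C$ independent of $\kappa$ and $\psi$. Letting $\kappa\to0$, we see that the first derivatives of $\sigma|_L$ are measures. So $\sigma|_L$ is given by a $BV$ function. \qed

\medskip
Define the \emph{variance} $v=w-|f|^2$. For continuous $\ell:L\cap B_6\to\R^4$, expanding the square in \eqref{e:moments} gives on $B_3$
\begin{equation}\label{e:variance}
h_i^{-1}|z-\beta_i\ell(y)|^2\mu_i\to\sigma|_{B_3\setminus L}+\big(v+|f-\ell|^2\big)dy .
\end{equation}
The choice $\ell=f$ shows that $v\ge0$.

\medskip\noindent
{\bf Claim 4:} $v=0$ a.e.\ on $L\cap B_2$.

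\medskip
Fix $s=\tau^m$ and $x'=(y',z')\in B_2$ with $|z'|<s/2$. Then $x'\in Z_s$ for all large $i$. Otherwise $|F_i|\le s^{-2}$ on $B_s(x')$ along a subsequence, and since $\Theta_i\ge\epsilon_0$ the measure $\bar\mu$ would be absolutely continuous there, contrary to Claim 1. We also have
\begin{equation}\label{e:growth}
\liminf_i\frac{H_i(x',s)}{h_i}\ge c(n)\,s^{-2}\fint_{L\cap B_s(y')}v\,dy .
\end{equation}
To see this, assume that the lower limit is finite and take a subsequence which realizes it. The optimal planes $L_i'$ for $H_i(x',s)$ satisfy $\int_{B_{8s}(x')}d_{L_i'}^2d\mu_i=O(h_i)=o(\Theta_i)$, so they converge to $L$. They are therefore graphs $z=\beta_i\ell_i(y)$ of affine maps, and $d_{L_i'}\ge\frac12|z-\beta_i\ell_i(y)|$. By the triangle inequality $h_i^{-1}\beta_i^2\int_{B_{8s}(x')}|\ell_i|^2d\mu_i$ is bounded. The first limit in \eqref{e:moments} then bounds the coefficients of $\ell_i$, so we may assume $\ell_i\to\ell$. Now \eqref{e:growth} follows from \eqref{e:variance}.

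Raise \eqref{e:growth} to the power $\alpha$ and integrate in $x'$. By Fatou's lemma and \eqref{e:f2},
\[
\tau^{-2\alpha m}\int_{L\cap B_{2-s}}\Big(\fint_{L\cap B_s(y')}v\Big)^\alpha dy'\le C\liminf_i\frac{S_i(B_2,\tau^m)}{h_i^\alpha}\le C\,2^m ,
\]
with $C$ independent of $m$. Recall that $\tau^{-2\alpha m}\ge4^m$. Letting $m\to\infty$, Lebesgue differentiation and Fatou's lemma give $\int_{L\cap B_2}v^\alpha=0$. \qed

\subsection{The Curvature Away from the Plane}

We may assume that either $h_i\to0$ or $\inf h_i>0$. In the second case Claim 2 gives
\begin{equation}\label{e:case2}
\mu_i(D)=o(h_i)\quad\text{for compact }D\subseteq B_8\setminus L .
\end{equation}
In the first case \eqref{e:tilt} and Theorem \ref{t:eps} give
\begin{equation}\label{e:case1}
\sup_D|F_i|=O(h_i^{1/2})\quad\text{for compact }D\subseteq B_8\setminus L .
\end{equation}

\medskip\noindent
{\bf Claim 5:} $\sigma\le C(n)|z|^2dx$ on $B_2\setminus L$.

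\medskip
If \eqref{e:case2} holds then $\sigma=0$ off $L$, so assume $h_i\to0$. By \eqref{e:case1} and Fatou's lemma it suffices to show, for each $x_0=(y_0,z_0)\in B_2\setminus L$, that
\begin{equation}\label{e:outer}
\limsup_i\ h_i^{-1/2}|F_i|(x_0)\le C(n).
\end{equation}
We work along a subsequence which realizes the upper limit. Let $\Gamma=\{(y,-tz_0):y\in L,\ t\ge0\}$ be the shadow of $L$ as seen from $x_0$. The complement $U$ of $\Gamma$ in the Euclidean ball $B_7$ is star-shaped about $x_0$ and misses $L$. In the radial gauge centered at $x_0$ we have
\[
A_i(x')=\int_0^1t\,F_i\big(x_0+t(x'-x_0)\big)[x'-x_0]\,dt ,
\]
so \eqref{e:case1} gives $|A_i|=O(h_i^{1/2})$ on compact subsets of $U$.

Choose unit vectors $\xi_i$ in the Lie algebras so that the real $2$-forms $\omega_i=h_i^{-1/2}\langle F_i,\xi_i\rangle$ satisfy $|\omega_i|(x_0)\ge c(n)h_i^{-1/2}|F_i|(x_0)$. These forms are locally uniformly bounded on $U$. By the Bianchi identity and the Yang-Mills equation, $d\omega_i$ and $d^*_{g_i}\omega_i$ are locally $O(h_i^{1/2})$. Interior $W^{1,2n}$ estimates for $d+d^*$ give a locally uniform limit $\omega$, which satisfies
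\[
d\omega=d^*\omega=0\ \text{ on }U,\qquad\int_U|z|^2|\omega|^2\le1 .
\]
Since $|z|^{-2}$ is locally integrable on $\R^4$, we have $\|\omega\|_{L^1(B_7)}\le C(n)$.

We next remove $\Gamma$. Write $z=(z_1,\hat z)\in\R\times\R^3$, with the first axis along $z_0$. The $t$-neighborhood $\Gamma_t$ of $\Gamma$ in $B_7$ lies in $\{|\hat z|<t\}$, and so
\[
\int_{\Gamma_t}|z|^{-2}\le C\int_{|\hat z|<t}\int_\R\frac{dz_1}{z_1^2+|\hat z|^2}\,d\hat z\le Ct^2 .
\]
It follows that
\[
t^{-1}\int_{\Gamma_t}|\omega|\le C\Big(\int_{\Gamma_t}|z|^2|\omega|^2\Big)^{1/2}\to0\quad\text{as }t\to0 .
\]
Cutting off test forms at distance $t$ from $\Gamma$, we conclude that $d\omega=d^*\omega=0$ weakly on all of $B_7$. Thus $\omega$ is harmonic, and $|\omega|(x_0)\le C\|\omega\|_{L^1}\le C(n)$. This proves \eqref{e:outer}. \qed

\subsection{Proof of Theorem \ref{t:dichotomy}}\label{ss:end}

Let $x'=(y',z')\in B_1$. Suppose first that $|z'|\le9\tau$. Let $\ell$ be the first order Taylor polynomial of $f$ at $y'$. By Claim 3 and $\|f\|_{L^2}\le1$ we have $|f-\ell|\le C(n)\tau^2$ on $L\cap\overline B_{18\tau}(y')\subseteq B_2$. We use the graph of $\beta_i\ell$ as a competitor for $H_i(x',\tau)$. By \eqref{e:variance} and Claims 4 and 5,
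\[
\limsup_i\frac{H_i(x',\tau)}{h_i}\le C(n)\,\tau^{2-n}\big(\tau^{n+2}+\tau^4\tau^{n-4}\big)\le C(n)\,\tau^2 .
\]
Suppose next that $|z'|>9\tau$. If $h_i\to0$ then $x'\notin Z_\tau$ for large $i$, by \eqref{e:case1}. Otherwise $H_i(x',\tau)=o(h_i)$, by \eqref{e:case2}.

The functions $H_i(\cdot,\tau)/h_i$ are uniformly bounded on $B_1$, and $B_1\cap\{|z|\le9\tau\}$ has volume at most $C(n)\tau^4$. By Fatou's lemma,
\[
\limsup_i\frac{S_i(B_1,\tau)}{H_i^\alpha}\le C(n)\,\tau^{2\alpha}.
\]
If $C_1$ is larger than this dimensional constant, then \eqref{e:f1} is contradicted. \qed

\section{Proof of the Curvature Estimates}

In this section we sum Theorem \ref{t:dichotomy} over all locations and scales. The outcome is the following estimate, from which Theorems \ref{t:sum} and \ref{t:main} follow quickly.

\begin{theorem}[Summability of the Excess]\label{t:excess}
For $0<\alpha\le\frac12$ there is $\tau=\tau(n,\alpha)\in(0,10^{-2}]$ such that on a normalized ball, with $r_k=\tau^k$ and $U_k=\{\rho>4Rr_k\}$,
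\[
\sum_{k\ge0}S(U_k,r_k)\le C(n,\alpha)\,\mu(B_1(p)).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{t:excess}}

Write $S_k=S(U_k,r_k)$, so that $S_0=0$. If $x\in Z_r$, then \eqref{e:lower} gives $H(x,r)^\alpha\le C(n)r^{4-n}\mu(B_{8r}(x))$. By Fubini's theorem,
\begin{equation}\label{e:trivial}
S(U,r)\le C(n)\,\mu(B_{8r}(U)).
\end{equation}
In particular the sequence $S_k$ is bounded.

Integrate \eqref{e:dichotomy}, with $r=r_k$, over $x\in U_k\cap Z_{r_k}$ against $r_k^{-n}dv_g$. If $x'\in Z_{r_{k+1}}$ and $\rho(x')>5Rr_k$, then $B_{r_k/2}(x')\subseteq U_k\cap Z_{r_k}$, because $r_A$ is $1$-Lipschitz. So the left side is at least $c(n)S(\{\rho>5Rr_k\},r_{k+1})$. We estimate the rest of $S_{k+1}$ by \eqref{e:trivial}. On the right side we use that $B_{2r_k}(x)\subseteq U_{k+m}$ for $x\in U_k$ and $m\ge1$. The result is
\begin{equation}\label{e:recursion}
S_{k+1}\le C_3\tau^{2\alpha}S_k+C_3\,a\sum_{m\ge1}2^{-m}S_{k+m}+C(n,\alpha,\tau,a)\,T_k ,
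\end{equation}
where $C_3=C_3(n)\ge1$ and
\begin{align*}
T_k={}&\mu\big(\{Rr_{k+1}<\rho<6Rr_k\}\big)+r_k^\alpha\,\mu(B_1(p))\\
&+\sum_{m\ge0}2^{-m}\int_{\{\rho>Rr_k\}}\big(\Phi(\theta_{Rr_k})-\Phi(\theta_{2^{-m}r_k})\big)\,d\mu .
\end{align*}

We claim that $\sum_kT_k\le C\mu(B_1(p))$. The sets in the first term have bounded overlap, and the second term is geometric. For the third, fix $m$ and a point $y$. The function $r\mapsto\Phi(\theta_r(y))$ is nondecreasing on $(0,\rho(y))$ with values in $[0,1]$, and each radius lies in at most $m+11$ of the intervals $[2^{-m}r_k,Rr_k]$. So the sum over $k$ of the integrands at $y$ is at most $m+11$. This proves the claim.

Now fix $\tau$ and $a$ with $C_3\tau^{2\alpha}\le\frac14$ and $C_3a=\frac18$. For $\frac34\le\lambda<1$ the sum $\Sigma=\sum_k\lambda^kS_k$ is finite. Multiply \eqref{e:recursion} by $\lambda^k$ and sum. Since $\sum_{m\ge1}(2\lambda)^{-m}\le2$, we get
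\[
\Sigma\le\sum_k\lambda^kS_{k+1}\le\tfrac14\Sigma+\tfrac14\Sigma+C(n,\alpha)\,\mu(B_1(p)).
\]
Absorb the first two terms and let $\lambda\to1$. \qed

\subsection{Proof of Theorem \ref{t:sum}}

Let $\alpha=\frac12\min\{q,1\}$, so that $\epsilon_A^q\le\epsilon_A^{2\alpha}$. We first work on a normalized ball. Let $k_0$ be the first index with $4Rr_{k_0}<\frac12$. Suppose $x\in B_{1/2}(p)$ and $s=r_A(x)\in[r_{k+1},r_k)$ for some $k\ge k_0$. Then $x\in U_k\cap Z_{r_k}$. For every $(n-4)$-plane $L$ we have $\fint_{B_s(x)}d_L^{-2}\le C(n)s^{-2}$, so Lemma \ref{l:local} and the Cauchy-Schwarz inequality give
\[
\epsilon_A(x)^2\le Cs^4\fint_{B_s(x)}d_L^{-2}\ \fint_{B_s(x)}d_L^2|F|^2\le Cs^{2-n}\int_{B_s(x)}d_L^2\,d\mu .
\]
Hence $\epsilon_A(x)^2\le C(n,\tau)H(x,r_k)$, and Theorem \ref{t:excess} yields
\[
\int_{B_{1/2}(p)\cap\{r_A<r_{k_0}\}}\epsilon_A^q\,r_A^{-4}\le C\sum_kS_k\le C(n,q)\,\mu(B_1(p)).
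\]

In the general case we cover $B_{3/2}$ by $C(n,K)$ small balls and apply this estimate to each of them after rescaling. This bounds the part of \eqref{e:sum} over $\{r_A<r_*\}$ by $C\Lambda$, for some $r_*=r_*(n,K,q)>0$. On $\{r_A\ge r_*\}$ Lemma \ref{l:local} gives $\epsilon_A\le C\Lambda^{1/2}$, so this set contributes at most $C\Lambda^{q/2}$. \qed

\subsection{Proof of Theorem \ref{t:main}}

Let $q=\frac4{j+2}$. If $x'\in B_1$ and $d(x,x')<r_A(x')/8$, then $\frac78r_A(x')\le r_A(x)\le\frac98r_A(x')$, and so $x'\in B_{r_A(x)/4}(x)$. By Fubini's theorem, H\"older's inequality and Lemma \ref{l:local},
\[
\int_{B_1}|\nabla^jF|^q\le C\int_{B_{3/2}}\Big(\fint_{B_{r_A(x)/4}(x)}|\nabla^jF|^q\Big)dv_g(x)\le C\int_{B_{3/2}}\epsilon_A^q\,r_A^{-4}.
\]
Theorem \ref{t:sum} completes the proof. \qed

\section{Proof of the Energy Identity}\label{s:identity}

We prove Theorem \ref{t:identity} by passing to a flat tangent measure, choosing one good four dimensional slice, and extracting the bubbles on that slice.

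\subsection{Reduction to a Plane}

The density $e$ is upper semicontinuous. Each tangent measure $\bar\mu$ of $\mu_\infty$ is a limit of energy measures of rescalings of the $A_i$, and $t^{4-n}\bar\mu(B_t(0))$ is constant. By \eqref{e:mono} we have $\Pi_xx=0$, and testing \eqref{e:stat} with $X=\psi x$ shows that $\bar\mu$ is a cone. By \eqref{e:mono} and \eqref{e:split}, it is translation invariant along its spine, the subspace of points where its density equals that at the origin.

In this situation the Federer-Almgren stratification theorem, in the general form of \cite{Wh}, states that the points at which every tangent measure has a spine of dimension at most $d$ form a set of Hausdorff dimension at most $d$. Let $\cS$ be this set for $d=n-5$.

Fix $x\notin\cS$ and put $e=e(x)$. Some tangent measure at $x$ is the product of $dy$ on an $(n-4)$-plane $L$ with a dilation invariant Radon measure on $\R^4$, and so it equals $e\,dy$. After passing to a subsequence and rescaling about $x$, we may thus assume that $g_i\to\delta$ smoothly and $\mu_i\to e\,dy$ on compact subsets of $\R^n$. By Theorem \ref{t:eps}, $|F_i|\to0$ locally uniformly off $L$. By Lemma \ref{l:tilt}, $F_i[L]\to0$ in $L^2_{loc}$.

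\subsection{Choice of a Slice}

Let $\chi(z)$ be a cutoff which is supported in $\{|z|<1\}$ and equals $1$ on $\{|z|\le\frac12\}$, and let $u_i(y)=\int\chi|F_i|^2dz$. Then $u_i\to e$ weakly. Applying \eqref{e:stat} to $X=\psi(y)\chi(z)\partial_{y^b}$ shows that $\nabla u_i=\dv Y_i+Y_i'$, where $Y_i,Y_i'\to0$ in $L^1_{loc}$. Allard's strong constancy lemma \cite{Al86} says that nonnegative functions with these properties converge in $L^1_{loc}$.

We combine this with the weak $L^1$ bound for the maximal function of $y\mapsto\int_{|z|<1}|F_i[L]|^2dz$, and with Theorem \ref{t:sum} for $q=1$. This gives $y_i\in L\cap B_{1/2}$ such that the slices $D_i=\{(y_i,z):|z|\le\frac12\}$ satisfy
\begin{equation}\label{e:slice}
\int_{D_i}|F_i|^2\to e,\qquad
\sup_{r\le1}\ r^{4-n}\!\!\int_{|y-y_i|<r,\ |z|<1}\!\!|F_i[L]|^2\to0,\qquad
\int_{D_i}|F_i|\,r_{A_i}^{-2}\le C .
\end{equation}
Indeed, the first two conditions hold off sets of $y_i$ whose measure tends to zero, and the third holds on at least half of $L\cap B_{1/2}$. Put $D_i^\delta=D_i\cap\{r_{A_i}^2|F_i|>\delta\}$. The third condition gives
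\begin{equation}\label{e:sliceneck}
\int_{D_i\setminus D_i^\delta}|F_i|^2\le C\delta .
\end{equation}

\subsection{Proof of Theorem \ref{t:identity}}

Consider any sequence $x_i\in D_i^\delta$ with $\delta>0$ fixed, and let $s_i=r_{A_i}(x_i)$. Then $s_i\to0$. Otherwise, along a subsequence, $|F_i|$ is bounded on balls of a fixed size about $x_i$. As the limit measure is singular, the energy of slightly smaller balls tends to zero, and Theorem \ref{t:eps} gives $|F_i|(x_i)\to0$, which is impossible.

Blow up at $(x_i,s_i)$. By monotonicity, \eqref{e:slice} and \eqref{e:split}, the energy measures subconverge to $dy\times\mu'$ for a finite measure $\mu'$ on $\R^4$. By Theorem \ref{t:eps}, every atom of $\mu'$ has mass at least $c(n)$, and the curvature stays locally bounded away from the finitely many planes over the atoms. There the connections subconverge smoothly modulo gauge \cite{Uh2,Na}. The limit has $F[L]=0$, so it is pulled back from $\R^4$, and it extends over the atoms by \cite{Uh1}. The convergence is smooth on the unit ball, so the limit has $|F|(0)\ge\delta$. We have thus produced a bubble $B$ which occurs at $x$. Theorem \ref{t:eps}, applied at large radii, gives $E[B]\ge c(n)$.

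Let $B^1,\dots,B^N$ be distinct bubbles obtained in this way along a common subsequence, with data $(x_i^b,s_i^b)$. Let $K_b\subseteq\R^4$ be compact sets which avoid the respective atoms. For large $i$ the sets $x_i^b+s_i^bK_b$ lie in $D_i$, since $|F_i|(x_i^b)\to\infty$ forces $d_L(x_i^b)\to0$.

These sets are also eventually disjoint. Suppose that those with indices $b\ne c$ meet along a subsequence, with $s_i^c\le s_i^b$. Distinctness forces $s_i^c/s_i^b\to0$, and so $(x_i^c-x_i^b)/s_i^b$ accumulates in $K_b$. But $(s_i^b)^2|F_i|(x_i^c)\to\infty$, whereas the rescaled curvature is bounded near $K_b$. This is a contradiction. By \eqref{e:slice} we conclude that
\[
\sum_bE[B^b]\le e,\qquad N\le C(n)\,e .
\]

Choose such a family with $N$ maximal among all subsequences. We claim that for each $\delta>0$ the sets $K_b$ can be chosen so that
\begin{equation}\label{e:cover}
D_i^\delta\subseteq\bigcup_b\big(x_i^b+s_i^bK_b\big)\quad\text{for all large }i .
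\end{equation}
If not, a diagonal argument gives a subsequence and points $x_i\in D_i^\delta$ which eventually leave every union of this form. They produce a bubble, which by maximality is not distinct from some $B^b$. Along a further subsequence we then have $r_{A_i}(x_i)\ge c\,s_i^b$ and $(x_i-x_i^b)/s_i^b\to w\in\R^4$. The first property says that the curvature, rescaled by $s_i^b$, is bounded near $w$. So $w$ is not an atom, and this contradicts the choice of the $x_i$.

Finally, \eqref{e:slice}, \eqref{e:sliceneck}, \eqref{e:cover} and the smooth convergence over each $K_b$ give $e\le\sum_bE[B^b]+C\delta$. Let $\delta\to0$. \qed

\section{Sharpness of the Estimates}\label{s:examples}

We now verify Remark \ref{r:sharp} and the comments after Theorem \ref{t:sum}. Let $G=\mathrm{SU}(2)$, let $g$ be Euclidean, and let $q=\frac4{j+2}$.

\subsection{Large Energy}

Fix distinct points $z_1,\dots,z_N\in\R^4$ with $|z_b|<\frac14$. The 't Hooft ansatz \cite{JNR} associates to the potential
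\[
1+\sum_{b=1}^N\frac{\lambda^2}{|z-z_b|^2}
\]
a smooth instanton of charge $N$, whose energy is a fixed multiple of $N$. Let $A_\lambda$ be its pullback to $\R^{n-4}\times\R^4$. Then $\int_{B_2}|F_{A_\lambda}|^2\le C(n)N$.

As $\lambda\to0$, the blow up at $z_b$ and scale $\lambda$ converges smoothly on $\R^4\setminus\{0\}$ to the standard instanton $B$. We have $\nabla^jF_B\not\equiv0$, since otherwise $|F_B|^2$ would be a polynomial. By scaling and Fatou's lemma,
\[
\liminf_{\lambda\to0}\int_{B_1}|\nabla^jF_{A_\lambda}|^q\ge c(n,j)\,N .
\]
This gives the lower bound $c\Lambda$ for $\Lambda\ge C(n)$. For $q'>q$ the same argument gives $\int_{B_1}|\nabla^jF_{A_\lambda}|^{q'}\ge c\lambda^{4-(j+2)q'}\to\infty$.

\subsection{Small Energy}

Let $u(x^1,x^2)$ be a harmonic polynomial of degree $j+1$, and let $0\ne\xi\in\mathfrak{su}(2)$. The abelian connection $A=t\,u\,dx^3\otimes\xi$ is Yang-Mills. It has $\int_{B_2}|F_A|^2=ct^2$ and $\int_{B_1}|\nabla^jF_A|^q=c't^q$ with $c,c'>0$. This gives the lower bound $c\Lambda^{2/(j+2)}$ for every $\Lambda$, and completes the proof of Remark \ref{r:sharp}.

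\subsection{Necks}

Take $N=1$ and $z_1=0$. Then $|F_{A_\lambda}|=c\lambda^2(\lambda^2+|z|^2)^{-2}$, and $r_{A_\lambda}$ is comparable to $\lambda+|z|$ on $B_1$. Hence $\int_{B_1}r_{A_\lambda}^{-4}\ge c\log(1/\lambda)$, so \eqref{e:sum} fails for $q=0$. Moreover $r_{A_\lambda}^2|F_{A_\lambda}|\le\delta$ on $B_1\cap\{|z|\ge C\lambda\delta^{-1/2}\}$, and for $\delta<1$ and small $\lambda$ this region has energy at least $c\delta^2$. So the power of $\delta$ in \eqref{e:neck} cannot exceed $2$.

\end{document}
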